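# A Ferrand–Obata theorem for path geometries

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a smooth path geometry on a closed 3-manifold is flat if its automorphism group is non-compact. There is no assumption of analyticity, and none on the structure of the group or on its dynamics. This settles the Lichnerowicz problem for this parabolic geometry of real rank two. It also gives projective Lichnerowicz theorems for arbitrary affine connections and Finsler metrics on closed surfaces. The analogous statement is false in every higher dimension.

## 1. Introduction

As in Bor–Willse [BW], a *path geometry* is a 3-manifold $M$ with two line fields $L_1,L_2$ spanning a contact distribution. Locally it is an equation $y''=f(x,y,y')$ up to point transformations. It is *flat* if it is locally isomorphic to the geometry of lines in $\mathbb{RP}^2$. Everything in this paper is $C^\infty$.

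The local theory of symmetries, recalled in [BW, §1.1], goes back to Lie and Tresse. A flat geometry has an 8-dimensional symmetry algebra, and a non-flat one has at most a 3-dimensional one. We address the global question: can a closed non-flat path geometry have a non-compact automorphism group?

### Previous results

Path geometries are parabolic geometries, with model group $\mathrm{PGL}_3(\mathbb R)$ of real rank two.

* **Rank one.** A closed conformal Riemannian manifold with non-compact conformal group is the round sphere (Ferrand [Fe], Obata [O]), as Lichnerowicz had conjectured. Schoen [S] proved the strictly pseudoconvex CR analogue, and Frances [F1] treated all rank-one parabolic geometries. Frances asked whether, in general, a closed parabolic geometry with an essential automorphism group must be flat; see [Alt] and the introduction of [E].
* **Rank at least three.** There are many counterexamples [F2, CCM, E, Ald].
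* **Rank two.** For closed conformal Lorentzian 3-manifolds, Frances and Melnick [FM] proved flatness when the metric is real-analytic and the identity component of the group is essential.
* **Path geometries.** Rigidity was known when additional structure is preserved. Ghys [G] treated contact Anosov flows with smooth stable and unstable bundles. Falbel, Mion-Mouton and Veloso [FMV1] classified the closed examples in which a non-compact group also preserves a contact form. Mion-Mouton [M1] treated partially hyperbolic automorphisms that have no wandering points and preserve a smooth transverse line field. In [M2, §1.2] he posed the problem of dropping the additional structure, and he constructed flat examples whose automorphisms preserve neither a contact form nor a transverse line field.

### New results

**Main Theorem.** *Let $(M,L_1,L_2)$ be a path geometry on a closed connected 3-manifold. If it is not flat, then its automorphism group is compact in the $C^\infty$ topology, hence also in the compact-open topology.*

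Non-zero curvature at one point suffices, so the geometry may be flat on open subsets. Infinite discrete groups are excluded, as well as non-compact flows. To my knowledge this is the first theorem of this kind for a curved parabolic geometry of higher rank that has no further hypothesis.

**Corollary A.** *The automorphism group of a closed connected non-flat path geometry preserves a Riemannian metric, a contact form up to sign, and a transverse line field. In particular, a closed connected path geometry with essential automorphism group is flat.*

**Corollary B.** *Consider a spray on a closed connected surface, for example the geodesic spray of an affine connection or of a Finsler metric. If the group of diffeomorphisms preserving its oriented unparametrized geodesics is non-compact, then the geodesics are straight lines in suitable local coordinates. In particular, a projective structure on such a surface is flat if its automorphism group preserves no connection in the class.*

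The projective Lichnerowicz theorems of Matveev [Ma1, Ma2] concern Levi-Civita connections. Corollary B needs no metric.

**Corollary C.** *On a closed connected non-flat path geometry, the group of contact diffeomorphisms that map chains to chains is compact.*

We do not classify the flat examples. The constructions of [M2] show that they are abundant.

### Method

We construct a finite invariant measure on an open set where the group acts by isometries. This is easy if both curvatures of the geometry are non-zero at some point. Otherwise one of the two foliations is transversely projective on an open set. The main step, Proposition 3, finds there an invariant transverse area of finite mass, even when Liouville's basic invariants vanish. We lift this area to an invariant surface in $M$. One local geometry escapes the construction, that of the Hooke conics [BW, §4.3], and we treat it by a separate global argument.

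The local invariants we use are classical, and the case division parallels the local classifications in [L, Ka, FMV2]. The finiteness of the area and the global argument are new.

## 2. Classical facts

For the following see [C], [IL, §8.6], [ČS] and [NS].

**(F1) Curvature.** Near each point there are coordinates $(x,y,p)$ centred at that point in which
$$L_1=\mathbb R\,\partial_p,\qquad L_2=\mathbb R X,\qquad X=\partial_x+p\,\partial_y+f\,\partial_p .$$
There are natural sections $Q_1$ of $(L_1^*)^{3}\otimes L_2^*$ and $Q_2$ of $L_1^*\otimes (L_2^*)^{3}$. Their components in the frame $\partial_p,X$ are
$$q_1=f_{pppp},\qquad q_2=X^2f_{pp}-4Xf_{yp}-f_pXf_{pp}+4f_pf_{yp}-3f_yf_{pp}+6f_{yy}.$$
The geometry is flat if and only if $Q_1=Q_2=0$. Exchanging $L_1$ and $L_2$ exchanges $Q_1$ and $Q_2$, up to non-zero constants.

**(F2) Rigidity.** Let $M$ be connected. If automorphisms $g_k$ converge smoothly on some non-empty open set to a local diffeomorphism, then they converge smoothly on $M$ to an automorphism. Indeed, their lifts to the Cartan bundle preserve a parallelism and converge at a point, so [Ko, Theorem I.3.2] applies.

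**(F3) Projective structures on a surface.** Put $K=\Lambda^2T^*$. Two torsion-free connections have the same unparametrized geodesics exactly when
$$\hat\nabla_vw=\nabla_vw+\Upsilon(v)w+\Upsilon(w)v$$
for a 1-form $\Upsilon$. On $K$ one then has $\hat\nabla=\nabla-3\Upsilon$.

Suppose $\nabla$ preserves an area form $\varepsilon$, so that its Ricci tensor is symmetric. For a function $u>0$, the choice $\Upsilon=-du/u$ gives the unique connection in the class that preserves $u^{-3}\varepsilon$. For it,
$$\widehat{\mathrm{Ric}}=\mathrm{Ric}+u^{-1}\nabla du,\qquad u^2\gamma'\text{ is }\hat\nabla\text{-parallel along each }\nabla\text{-geodesic }\gamma. \tag{1}$$

The *Liouville tensor*
$$Y(v,w)=(\nabla_v\mathrm{Ric})(w,\cdot)-(\nabla_w\mathrm{Ric})(v,\cdot)$$
is a section of $K\otimes T^*$ that depends only on the projective class. It vanishes exactly when the class is flat.

If $f=a_0+a_1p+a_2p^2+a_3p^3$ with $a_i=a_i(x,y)$, the solutions of $y''=f$ are geodesics of the connection
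$$\Gamma^y_{xx}=-a_0,\quad \Gamma^x_{xx}=-\Gamma^y_{xy}=\tfrac13a_1,\quad \Gamma^x_{xy}=-\Gamma^y_{yy}=\tfrac13a_2,\quad \Gamma^x_{yy}=a_3. \tag{2}$$
This connection preserves $dx\wedge dy$, and
$$q_2=6\,Y(\partial_x,\partial_y)(\partial_x+p\,\partial_y). \tag{3}$$
In particular, $q_2$ is then affine in $p$.

**Liouville's invariants.** Write $Y=\omega\otimes\iota_R\omega$, with $\omega$ a local area form and $R$ a vector field. Then $\ell=R\otimes\omega^2$ is a well-defined section of $T\otimes K^2$. Under a projective change,
$$\hat\nabla_v\ell=\nabla_v\ell-5\Upsilon(v)\ell+\Upsilon(\ell)v. \tag{4}$$
Hence $\nabla_\ell\ell$ changes by $-4\Upsilon(\ell)\ell$, and $\operatorname{tr}\nabla\ell$ changes by $-3\Upsilon(\ell)$. So
$$\nu=\ell\wedge\nabla_\ell\ell\in\Gamma(K^5)$$
is a projective invariant. On an open set where $\ell\ne0$ and $\nu=0$, we have $\nabla_\ell\ell=\alpha\ell$, and
$$N=4\operatorname{tr}\nabla\ell-3\alpha\in\Gamma(K^2)$$
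is also a projective invariant.

## 3. Reduction to a transverse projective structure

From now on $M$ is closed, connected and not flat, and $G$ is its automorphism group.

**Lemma 1.** *Let $O\subset M$ be a $G$-invariant open set on which $L_1$ and $L_2$ carry smooth $G$-invariant norms. Then $O$ has a $G$-invariant Riemannian metric. If $G$ also preserves a finite non-zero Borel measure on $O$, then $G$ is compact.*

*Proof.* Local unit sections $X_1,X_2$ of $L_1,L_2$ are unique up to sign. Declaring $X_1,X_2,[X_1,X_2]$ orthonormal defines the metric.

Choose a compact set $C\subset O$ carrying more than half of the measure. Then $gC\cap C\neq\emptyset$ for all $g\in G$. Given a sequence $g_k$, choose $m_k\in C$ with $g_km_k\in C$. After passing to a subsequence, $m_k$, $g_km_k$ and the linear isometries $dg_k(m_k)$ converge. Near $\lim m_k$, the maps
$$g_k=\exp_{g_km_k}\circ\, dg_k(m_k)\circ\exp_{m_k}^{-1}$$
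therefore converge smoothly to a local isometry. Apply (F2). ∎

Suppose that $O=\{Q_1Q_2\neq0\}$ is non-empty. The conditions $|Q_1|=|Q_2|=1$ determine invariant norms on $L_1$ and $L_2$ over $O$. Since $\Lambda^3TM\cong(L_1\otimes L_2)^2$, the expression $|Q_1Q_2|^{1/2}$ is a continuous invariant density on $M$, and so has finite mass. By Lemma 1, $G$ is compact.

Exchanging $L_1$ and $L_2$ if necessary, we may therefore assume for the rest of the proof that
$$Q_1Q_2\equiv0,\qquad Q_2\not\equiv0. \tag{5}$$

**Charts.** Write $z=(x,y)$ and $I=(-2,2)$. By rescaling the coordinates of (F1), choose finitely many charts $\Omega_i\cong\{|z|<3\}\times I$ such that the *small boxes* $\{|z|<1\}\times(-1,1)$ cover $M$.

Let $\Delta$ be the disjoint union of the discs $\{|z|<3\}$, one for each chart, and let $\pi_i:\Omega_i\to\Delta$ be the projections. Let $\Delta_1\subset\Delta_2\subset\Delta$ be the compact sets given by $|z|\le1$ and $|z|\le2$. Norms on $\Delta$ are Euclidean, and $\varepsilon=dx\wedge dy$.

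In each chart, apply (2) to the cubic Taylor polynomial of $f$ in $p$ at $p=0$. This defines a connection $\nabla$, and hence tensors $Y,\ell,\nu$, which are **smooth on all of $\Delta$**. All our uniform estimates come from this.

Let $g\in G$ and $m\in\Omega_i\cap g^{-1}\Omega_j$. Since $g$ preserves $L_1$, there is a local diffeomorphism $\psi$ of $\Delta$ with $\psi\circ\pi_i=\pi_j\circ g$ near $m$. Call these maps *transition maps*. They include the changes of chart, for which $g=\mathrm{id}$. A subset of $\Delta$, or an object defined on one, is *invariant* if all transition maps preserve it. Put
$$W=\{z\in\Delta:\ q_2(z,\cdot)\not\equiv0\text{ on }I\}.$$
This set is open and non-empty.

**Lemma 2.**

1. *Over $W$, the function $f$ is a cubic polynomial in $p$, formula (3) holds, and $Y\ne0$.*
2. *If $z\in\overline W$ and $Y(z)\ne0$, then $z\in W$.*
3. *$W$ is invariant, and so is the projective class of $\nabla$ on $W$.*

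*Proof.* (1) Let $q_2(z,p_0)\neq0$. By (5), $q_1$ vanishes near $(z,p_0)$. Let $J\subset I$ be the largest open interval containing $p_0$ such that $q_1$ vanishes on a neighbourhood of $\{z\}\times J$. By (3), $q_2(z,\cdot)$ is a non-zero affine function on $J$.

Suppose that $J$ has an endpoint $p_*\in I$. Then $q_2$ or $\partial_pq_2$ is non-zero at $(z,p_*)$, so $\{q_2\ne0\}$ is dense near that point. By (5), $q_1$ vanishes near it, contradicting maximality. Thus $J=I$, which proves (1).

(2) By continuity (3) holds over $\overline W$.

(3) By (1), $\pi_i(m)\in W$ exactly when the germ of $Q_2$ at $m$ along the $L_1$-leaf is non-zero. This condition is $G$-invariant and independent of the chart.

Over $W$, the $L_2$-leaves project to geodesics. So, for a transition map $\psi$, the difference tensor $A=\psi^*\nabla-\nabla$ satisfies $A(v,v)\wedge v=0$ for an open set of vectors $v$ at each point. Being polynomial in $v$, this identity holds for all $v$. ∎

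Consequently, every object naturally constructed from the projective structure on $W$ is invariant.

## 4. An invariant area of finite mass

**Proposition 3.** *There is a non-empty invariant open set $W_0\subset W$ with a smooth positive invariant area density $\mu$ such that $\mu(W_0\cap\Delta_1)<\infty$.*

*Proof.* There are three cases.

**Case (a): $\nu\not\equiv0$ on $W$.** Take $W_0=W\cap\{\nu\ne0\}$ and $\mu=|\nu|^{1/5}$. This density is bounded on $\Delta_1$.

**Case (b): $\nu\equiv0$ and $N\not\equiv0$ on $W$.** Take $W_0=\{z\in W:N(z)\ne0\}$ and $\mu=|N|^{1/2}$. Since $\alpha$ is an eigenvalue of $\nabla\ell$, we have $|N|\le \mathrm{const}\,|\nabla\ell|$. So $\mu$ is bounded on the intersection of $W_0$ with any compact subset of $\Delta$.

**Case (c): $\nu\equiv0$ and $N\equiv0$ on $W$.** Here the density will in general be unbounded. Call the integral curves of the direction field of $\ell$ in $W$ the *leaves*. They are geodesics, because $\nu=0$.

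*Step 1: normal coordinates.* Choose local coordinates $(\xi,\eta)$ in which the leaves are $\xi=\mathrm{const}$. Then $a_3=0$ in the geodesic equation. Replacing $\eta$ by a function $\tilde\eta$ with $\tilde\eta_{\eta\eta}+a_2\tilde\eta_\eta=0$ and $\tilde\eta_\eta\neq0$, we also get $a_2=0$. The equation becomes
$$\eta''=a_0(\xi,\eta)+3k(\xi,\eta)\,\eta'.$$
Let $\nabla^0$ be its connection (2). Direct computation gives $\nabla^0\partial_\eta=-k\,d\xi\otimes\partial_\eta$ and
$$\mathrm{Ric}^0_{\eta\eta}=0,\qquad \mathrm{Ric}^0_{\xi\eta}=-k_\eta,\qquad \mathrm{Ric}^0_{\xi\xi}=k_\xi-\partial_\eta a_0-2k^2,$$
$$Y(\partial_\xi,\partial_\eta)=h\,d\xi+k_{\eta\eta}\,d\eta,\qquad h=\partial_\eta^2a_0-2k_{\xi\eta}+6kk_\eta .$$
Since $\ell$ is tangent to the leaves, $k_{\eta\eta}=0$. Write $k_\eta=\beta(\xi)$. Then
$$\ell=-h\,\partial_\eta\otimes(d\xi\wedge d\eta)^2,\qquad N=-h_\eta\,(d\xi\wedge d\eta)^2 .$$
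Thus $h=h(\xi)\neq0$, and $\nabla^0\ell=(h'/h-k)\,d\xi\otimes\ell$.

By (4), the projective change
$$\Upsilon=\sigma\,d\xi,\qquad \sigma=\tfrac15(h'/h-k),$$
gives a connection $\hat\nabla$ with $\hat\nabla\ell=0$. Again by (4), it is the only such connection in the class. So $\hat\nabla$ is defined on all of $W$ and is invariant. Its curvature on $K$ is the invariant 2-form
$$\Theta=-3\,d\Upsilon=-\tfrac35\beta(\xi)\,d\xi\wedge d\eta .$$

*Step 2: an Euler field.* We construct a non-empty invariant open union of leaves $W'\subset W$, and an invariant vector field on it which in normal coordinates has the form
$$E=(\eta-\eta_0(\xi))\,\partial_\eta. \tag{6}$$

If $\Theta\not\equiv0$, let $W'=\{\Theta\neq0\}$. This is a union of leaves, because $\beta$ depends only on $\xi$. On $W'$,
$$\hat\nabla\Theta=(\beta'/\beta-3\sigma)\,d\xi\otimes\Theta .$$
As a section of $K\otimes T^*$, this equals $\varphi Y$ for an invariant function $\varphi$. Its derivative $\varphi_\eta=-9\beta^2/(25h)$ is non-zero and independent of $\eta$. Let $E$ be the unique field tangent to the leaves with $E\varphi=\varphi$. It has the form (6).

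If $\Theta\equiv0$, let $W'=W$. Now $k$ and $\sigma$ depend only on $\xi$, and $\partial_\eta^2a_0=h(\xi)$. Hence
$$\widehat{\mathrm{Ric}}=\mathrm{Ric}^0-\nabla^0\Upsilon+\Upsilon\otimes\Upsilon=-h(\xi)\,(\eta-\eta_0(\xi))\,d\xi\otimes d\xi$$
for some function $\eta_0$. Let $E$ be the unique field with $Y(E,\cdot)=\widehat{\mathrm{Ric}}$. It also has the form (6).

In both cases put $W_0=\{z\in W':E(z)\ne0\}$. There the ratio $\ell/E$ is a section of $K^2$, and we define
$$\mu=|\ell/E|^{1/2}=|h(\xi)|^{1/2}\,|\eta-\eta_0(\xi)|^{-1/2}\,|d\xi\wedge d\eta| .$$
The local flow $\phi_t$ of $E$ satisfies
$$\phi_t^*\mu=e^{t/2}\mu. \tag{7}$$

*Step 3: uniform control along the leaves.* Choose $\delta>0$ such that every $\nabla$-geodesic with $\gamma(0)\in\Delta_1$ and $|\gamma'(0)|=1$ is defined on $[-2\delta,2\delta]$, stays in $\Delta_2$, and has $\frac12\le|\gamma'|\le2$. Along all these geodesics $|\mathrm{Ric}(\gamma',\gamma')|\le C_0$ for one constant $C_0$.

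Let $\gamma$ be such a geodesic, starting in $W'$ and tangent to a leaf. While it stays in $W$ it runs along that leaf, and we define $u(s)>0$ by
$$\ell=\pm u^{-4}\gamma'\otimes\varepsilon^2 .$$
In normal coordinates write $d\xi\wedge d\eta=\pm w^{-3}\varepsilon$ with $w>0$. By (1), both $\partial_\eta$ and $w^2\gamma'$ are $\nabla^0$-parallel along $\gamma$, so $\partial_\eta=\mathrm{const}\cdot w^2\gamma'$. The formula for $\ell$ then shows that $u$ is locally a constant multiple of $w$. From $\mathrm{Ric}^0_{\eta\eta}=0$ and (1) we get
$$u''+\mathrm{Ric}(\gamma',\gamma')\,u=0. \tag{8}$$
Writing $E=r(s)\gamma'$, we get from (6)
$$r'=1+2\rho r,\qquad \rho=u'/u. \tag{9}$$

By (8), $u$ stays bounded, so $\ell$ cannot tend to zero along $\gamma$. By Lemma 2(2), $\gamma$ therefore stays in $W$ on all of $[-2\delta,2\delta]$. It stays in $W'$, which is a union of leaves.

So $\rho$ is a finite solution of $\rho'=-\rho^2-\mathrm{Ric}(\gamma',\gamma')$ on the whole interval. If $|\rho(s)|>\sqrt{2C_0}$, comparison with $\rho'=-\rho^2/2$ gives blow-up within distance $2/|\rho(s)|$ of $s$, forwards or backwards. Therefore
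$$|\rho|\le C_1:=\max(\sqrt{2C_0},\,2/\delta)\quad\text{on }[-\delta,\delta].$$

*Step 4: finite mass.* Let $r_0=\min(\delta/2,\,1/(4C_1))$ and
$$P=\{z\in W_0\cap\Delta_2:\ |E(z)|\ge r_0/10\}.$$
Since $\ell$ is bounded on $\Delta_2$, the density $\mu$ is bounded on $P$. Thus $\mu(P)<\infty$.

We claim that for each $z\in W_0\cap\Delta_1$ there is an integer $j\ge0$ with $\phi_j(z)\in P$. If $|E(z)|\ge r_0$, take $j=0$. Otherwise take the geodesic from $z$ in the direction of $E$, so that $0<r(0)<r_0$. By (9), we have $\frac12\le r'\le\frac32$ as long as $r\le r_0$ and $s\le\delta$. So $r$ reaches $r_0$ at some $s\le2r_0\le\delta$.

Along the flow of $E$ we have $ds/dt=r$. Hence $d(\log r)/dt=r'\in[\frac12,\frac32]$ until $r$ reaches $r_0$. At the last integer time $j$ up to that moment, $r\ge e^{-3/2}r_0$, and so $|E|\ge r/2\ge r_0/10$. This proves the claim.

Each $\phi_j$ is injective on its domain, so (7) gives
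$$\mu(W_0\cap\Delta_1)\le\sum_{j\ge0}\mu(\phi_j^{-1}P)\le\mu(P)\sum_{j\ge0}e^{-j/2}<\infty. \qquad ∎$$

## 5. Proof of the Main Theorem

Fix $W_0$ and $\mu$ as constructed above. Let $V_0\subset M$ be the $G$-invariant open set of points lying over $W_0$, and put $O=V_0\cap\{Q_2\ne0\}$.

Locally on $W_0$, choose an area form $\omega$ with $|\omega|=\mu$, and write
$$Y=\omega\otimes\lambda,\qquad \lambda=\iota_R\omega .$$
The vector field $R$ is invariant and nowhere zero. The pair $(\omega,\lambda)$ is invariant up to a common sign. Let $D$ be the connection in the projective class that preserves $\mu$; it is invariant.

By (3), a point of $V_0$ lies in $O$ exactly when $d\pi_i(L_2)\neq\mathbb RR$ there. Hence $v\mapsto|\lambda(d\pi_i v)|$ is a $G$-invariant norm on $L_2$ over $O$. The condition $|Q_2|=1$ then gives one on $L_1$. **By Lemma 1, it remains to find a finite non-zero $G$-invariant measure on $O$.**

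Call a smooth tensor field on $W_0$ *admissible* if it is defined locally up to sign and is invariant up to sign. At a point of $W_0$ choose a vector $e$ with $\lambda(e)=1$. Call a tensor at that point *stable* if its components in the frame $(e+tR,R)$ do not depend on $t$. The stable covectors are the multiples of $\lambda$. The stable bilinear forms are the linear combinations of $\lambda\otimes\lambda$ and $\omega$.

### 5.1. Some admissible tensor field is not everywhere stable

Let $F(t)$ be the sum of the squares of its components in the frame $(e+tR,R)$. This is a polynomial in $t$ of bounded degree, and it is non-constant at some point. Let $d>0$ be its largest degree on $W_0$. The set $W_1$ where this degree is attained is open and invariant.

At each point of $W_1$, exactly one choice of $e$ makes the coefficient of $t^{d-1}$ vanish. This $e$ is smooth, and changing the sign of $\omega$ replaces it by $-e$. Declaring $(e,R)$ orthonormal therefore defines an invariant Riemannian metric on $W_1$.

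For $m\in M$ over $W_1$, let $\theta(m)\in[0,\pi/2]$ be the angle, in this metric, between the lines $d\pi_i(L_2)$ and $\mathbb RR$. The function $\theta$ is $G$-invariant. As $p$ varies, it takes some value $\theta_0\in(0,\pi/2)$.

The set $S=\{\theta=\theta_0\}$ is a non-empty $G$-invariant surface in $O$. On $S\cap\Omega_i$, the map $\pi_i$ is a local diffeomorphism and is at most two-to-one. So $\mu$ lifts to a positive $G$-invariant density on $S$. Since the small boxes cover $M$, its mass is at most $2\mu(W_0\cap\Delta_1)<\infty$. This is the required measure.

### 5.2. Every admissible tensor field is everywhere stable

We show that in this case $O=M$.

*Step 1: the local structure.* Stability gives
$$\mathrm{Ric}^D=\kappa\,\lambda\otimes\lambda,\qquad D\lambda=a\,\lambda\otimes\lambda+b\,\omega,$$
where $(D\lambda)(v,w)=(D_v\lambda)(w)$ and $\kappa,a,b$ are admissible functions. It follows that $d\lambda=2b\omega$ and
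$$D_v(\lambda\otimes\lambda)(w,\cdot)-D_w(\lambda\otimes\lambda)(v,\cdot)=3b\,\omega(v,w)\,\lambda, \tag{10}$$
as one checks with $v=R$ and $w=e$. Since $d\kappa$ is a multiple of $\lambda$, the definition of $Y$ gives $Y=3\kappa b\,\omega\otimes\lambda$. Thus $3\kappa b=1$, and in particular $b\neq0$.

If $\varphi$ is an admissible function, then $d\varphi=\varphi_1\lambda$ with $\varphi_1$ admissible. So $d\varphi_1\wedge\lambda=0$, and $0=d^2\varphi=2b\varphi_1\omega$. Hence all admissible functions are locally constant.

The curvature of $D$ is $\mathcal R(v,w)v'=\mathrm{Ric}^D(w,v')v-\mathrm{Ric}^D(v,v')w$, which takes values in $\ker\lambda$. The Ricci identity for $\lambda$, together with (10), gives $3ab=0$. Therefore
$$D\lambda=b\,\omega,\qquad DR=b\,\mathrm{Id},\qquad \mathrm{Ric}^D=\kappa\,\lambda\otimes\lambda. \tag{11}$$
(These equations hold for the Hooke ellipses $y''=(xy'-y)^3$ of [BW].)

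Since $\ell=R\otimes\omega^2$, (11) gives $\nu=0$ and $N=5b\,\omega^2\neq0$ on $W_0$. So we are in case (b) of Proposition 3. Thus $W_0=\{z\in W:N(z)\neq0\}$ and $|N|=\mu^2$, whence $|b|=1/5$ and $|\kappa|=5/3$.

*Step 2: a geodesic starting in $W_0$ transversally to $R$ stays in $W_0$.* Take $\omega=u^{-3}\varepsilon$ with $u>0$. By the bound in case (b), $u$ has a positive lower bound on the intersection of $W_0$ with any compact subset of $\Delta$.

Let $\gamma:[0,1]\to\Delta$ be a $\nabla$-geodesic with $\gamma([0,1))\subset W_0$. Since $D\lambda$ is skew, (1) shows that $c=\lambda(u^2\gamma')$ is constant, and that
$$u''+\mathrm{Ric}(\gamma',\gamma')\,u=\kappa c^2u^{-3}. \tag{12}$$
The right side is bounded, so $u$ is bounded on $[0,1)$. Moreover,
$$Y(\partial_x,\partial_y)(\gamma')=c\,u^{-5},\qquad N=\pm u^{-6}\varepsilon^2 .$$
If $c\ne0$, the first formula and Lemma 2(2) give $\gamma(1)\in W$. The second then gives $\gamma(1)\in W_0$.

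*Step 3: the complement of $W_0$ is discrete.* Let $z_*\in\overline{W_0}\setminus W_0$, and let $B$ be a convex normal neighbourhood of $z_*$ for $\nabla$. By Step 2, for each $z\in B\cap W_0$, the geodesic in $B$ from $z$ to any point of $B\setminus W_0$ is tangent to $R$ at $z$.

If $B\setminus W_0$ contained a second point, the non-empty open set $B\cap W_0$ would therefore lie on the geodesic through that point and $z_*$. This is impossible. So $B\setminus W_0=\{z_*\}$, and $R$ is tangent to all the geodesic rays from $z_*$.

The smooth field $\ell$ is tangent to all these rays as well, so $\ell(z_*)=0$. Along the rays $c=0$, and (12) is linear. Its initial data on a small geodesic circle around $z_*$ are bounded, so $u$ is bounded near $z_*$. Since $|R|=u^6|\ell|$, we obtain
$$|R(z)|\le\mathrm{const}\,|z-z_*|\quad\text{near }z_*. \tag{13}$$

We have shown that $\overline{W_0}$ is open in $\Delta$. The points of $M$ over it form a non-empty open and closed set. Hence $\overline{W_0}=\Delta$, the set $\Delta\setminus W_0$ is discrete, and $R$ is bounded on $W_0\cap\Delta_1$.

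*Step 4: $Q_2$ has no zeros.* Let $\Sigma=V_0\cap\{Q_2=0\}$. In each chart, $\Sigma$ consists of the points $(z,p)$ with $z\in W_0$ and $\partial_x+p\,\partial_y$ parallel to $R(z)$. It is thus a graph over an open subset of $W_0$. So $\mu$ lifts to a density on $\Sigma$, of mass at most $\mu(W_0\cap\Delta_1)<\infty$.

The invariant field $R/b$ lifts to a vector field $Z$ on $\Sigma$. Since $\mathcal L_R\omega=d\lambda=2b\omega$, the flow of $Z$ multiplies area by $e^{2t}$.

We claim that $Z$ is complete. The orbits of $R$ are geodesics, so in a chart $Z=b^{-1}dx(R)\,X$. This is bounded on the small boxes, so $Z$ has bounded length for a Riemannian metric on $M$. An orbit with finite lifetime therefore converges to a point $m_*\in M$, and $Q_2(m_*)=0$. By (13), its projection cannot reach $\Delta\setminus W_0$ in finite time. So $m_*\in\Sigma$ and the orbit extends, which proves the claim.

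A diffeomorphism of a surface of finite positive area cannot multiply area by $e^2$. Hence $\Sigma=\emptyset$.

Finally, if there were a point $z_*\in\Delta\setminus W_0$, the ray leaving it in the direction $\partial_x$ would lift to points of $\Sigma$. So $W_0=\Delta$ and $O=M$.

The volume of the invariant metric of Lemma 1 is now a finite invariant measure on $O=M$. This completes the proof of the Main Theorem. ∎

## 6. Corollaries and sharpness

**Proof of Corollary A.** Average a Riemannian metric over the compact group $G$. The unit conormal of $L_1\oplus L_2$ is an invariant contact form up to sign. The orthogonal complement of $L_1\oplus L_2$ is an invariant transverse line field. ∎

**Proof of Corollary B.** Let $M$ be the circle bundle of oriented tangent directions. Let $L_1$ be vertical, and let $L_2$ be tangent to the lifted geodesics. The given group is a closed subgroup of the automorphism group of this path geometry. If it is non-compact, then $Q_1=Q_2=0$.

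Since $Q_1=0$, the geodesics with direction near any given one are geodesics of a local projective structure. A projective structure is determined by its geodesics in an open set of directions. Covering a fibre by finitely many overlapping arcs, we get a single projective structure near the base point. By (3) its Liouville tensor vanishes, so it is flat.

For the last assertion, a compact group of projective transformations preserves a connection in the class, by averaging. ∎

**Proof of Corollary C.** Čap and Žádník [ČŽ] proved that a contact diffeomorphism preserving the chains either preserves $L_1$ and $L_2$ or exchanges them. (Their hypothesis that $L_1$ and $L_2$ be integrable is automatic for line fields.) So the group contains the compact group $G$ with index at most two. ∎

**Compactness of $M$ is needed.** The geometry of $y''=y^2$ on $\mathbb R^3$ has $q_2=12$. It is preserved by the flow $(x,y,p)\mapsto(e^tx,e^{-2t}y,e^{-3t}p)$, which preserves no contact form.

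**Dimension three is needed.** The following example combines Egorov's connection with the quotient construction of [F2]. For $n\ge3$, take the connection on $\mathbb R^n$ whose only non-zero Christoffel symbol is $\Gamma^1_{22}=x_3$. It is Ricci-flat with non-zero curvature, so it is not projectively flat.

It is preserved by $\mathrm{diag}(t_1,\dots,t_n)$ whenever $t_1=t_2^2t_3$. So it descends to the closed manifold
$$H=(\mathbb R^n\setminus0)/\langle\mathrm{diag}(8,2,\dots,2)\rangle .$$
The flow $\mathrm{diag}(e^t,1,e^t,1,\dots,1)$ preserves it and has unbounded derivative at its fixed points on the $x_2$-axis.

The induced path geometry on $\mathbb PTH$ and the induced Lagrangian contact structure on $\mathbb PT^*H$ are therefore closed and non-flat, with non-compact automorphism group. Both higher-dimensional versions of the Main Theorem thus fail in every dimension $2n-1\ge5$.

## References

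* [Ald] T. Aldape, *Failure of Lichnerowicz-type result in parabolic geometries of real rank at least 3*, arXiv:2509.12542.
* [Alt] J. Alt, *Essential parabolic structures and their infinitesimal automorphisms*, SIGMA 7 (2011).
* [BW] G. Bor, T. Willse, *Chains of path geometries on surfaces: theory and examples*, arXiv:2201.09141.
* [C] É. Cartan, *Sur les variétés à connexion projective*, Bull. Soc. Math. France 52 (1924).
* [CCM] J. Case, S. Curry, V. Matveev, *On the Lichnerowicz conjecture for CR manifolds with mixed signature*, C. R. Math. 356 (2018).
* [ČS] A. Čap, J. Slovák, *Parabolic Geometries I*, AMS, 2009.
* [ČŽ] A. Čap, V. Žádník, *On the geometry of chains*, J. Differential Geom. 82 (2009).
* [E] J. Erickson, *Higher rank parabolic geometries with essential automorphisms and nonvanishing curvature*, arXiv:2202.08881.
* [F1] C. Frances, *Sur le groupe d'automorphismes des géométries paraboliques de rang 1*, Ann. Sci. École Norm. Sup. 40 (2007).
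* [F2] C. Frances, *About pseudo-Riemannian Lichnerowicz conjecture*, Transform. Groups 20 (2015).
* [Fe] J. Lelong-Ferrand, *Transformations conformes et quasi-conformes des variétés riemanniennes compactes*, Acad. Roy. Belg. Cl. Sci. Mém. 39 (1971).
* [FM] C. Frances, K. Melnick, *The Lorentzian Lichnerowicz conjecture for real-analytic, three-dimensional manifolds*, arXiv:2108.07215.
* [FMV1] E. Falbel, M. Mion-Mouton, J. M. Veloso, *Cartan connections and path structures with large automorphism groups*, arXiv:2105.02090.
* [FMV2] E. Falbel, M. Mion-Mouton, J. M. Veloso, *Reductions of path structures and classification of homogeneous structures in dimension three*, arXiv:2406.11509.
* [G] É. Ghys, *Flots d'Anosov dont les feuilletages stables sont différentiables*, Ann. Sci. École Norm. Sup. 20 (1987).
* [IL] T. Ivey, J. M. Landsberg, *Cartan for Beginners*, AMS, 2003.
* [Ka] V. Kartak, *Point classification of the second order ODE's by Ruslan Sharipov and its application to Painlevé equations*, arXiv:1204.0174.
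* [Ko] S. Kobayashi, *Transformation Groups in Differential Geometry*, Springer, 1972.
* [L] R. Liouville, *Sur les invariants de certaines équations différentielles et sur leurs applications*, J. École Polytechnique 59 (1889).
* [M1] M. Mion-Mouton, *Partially hyperbolic diffeomorphisms and Lagrangian contact structures*, Ergodic Theory Dynam. Systems 42 (2022).
* [M2] M. Mion-Mouton, *Geometrical compactifications of geodesic flows and path structures*, arXiv:2112.02900.
* [Ma1] V. Matveev, *Proof of the projective Lichnerowicz–Obata conjecture*, J. Differential Geom. 75 (2007).
* [Ma2] V. Matveev, *Pseudo-Riemannian metrics on closed surfaces whose geodesic flows admit nontrivial integrals quadratic in momenta, and proof of the projective Obata conjecture for two-dimensional pseudo-Riemannian metrics*, J. Math. Soc. Japan 64 (2012).
* [NS] P. Nurowski, G. Sparling, *Three-dimensional Cauchy–Riemann structures and second-order ordinary differential equations*, Class. Quantum Grav. 20 (2003).
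* [O] M. Obata, *The conjectures on conformal transformations of Riemannian manifolds*, J. Differential Geom. 6 (1971).
* [S] R. Schoen, *On the conformal and CR automorphism groups*, Geom. Funct. Anal. 5 (1995).
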